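\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\Nilp}{\mathrm{Nilp}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dR}{\mathrm{dR}}
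\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}

\title[Noncommutative supersingular K3 surfaces]{A Torelli Theorem for Noncommutative Supersingular K3 Surfaces in Mixed Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the twisted crystalline Torelli theorem of Bragg and Lieblich to noncommutative surfaces and to mixed characteristic. For odd $p$, we consider smooth proper categories, over possibly non-reduced bases on which $p$ is nilpotent, whose closed fibers are derived categories of twisted supersingular K3 surfaces. Topological Hochschild homology attaches an $F$-gauge to such a category. We prove that the resulting period morphism is an isomorphism from the moduli sheaf of marked categories to an orthogonal Rapoport--Zink functor, which is formally smooth of relative dimension 22 over the Witt vectors.

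As applications, we obtain a Torelli theorem for twisted K3 surfaces over the same bases, and we identify the fiber at infinity of a universal twistor family.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$ with ring of Witt vectors $W$. The K3 surfaces over $k$ of Picard number 22 are called \emph{supersingular}. Artin \cite{Artin} attached to them an invariant $1\le\sigma_0\le10$. For $p\geq 5$, Ogus \cite{Ogus79,Ogus83} identified the moduli space of marked supersingular K3 surfaces with a space of crystalline periods equipped with ample cones. Bragg and Lieblich \cite{BL} carried this over to all odd $p$ and to twisted surfaces $(X,\alpha)$, for which $\sigma_0$ can be 11. Their main theorem identifies the moduli space of twisted surfaces marked by a lattice $N$ with the space of ample cones over an open subset of a projective period domain $M_N$. Bragg \cite{Bragg1} then showed that the crystal of $(X,\alpha)$ classifies the derived category $D(X,\alpha)$ over $k$.

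These theorems see only a small part of the families in which $D(X,\alpha)$ moves. The variety $M_N$ lives in characteristic $p$ and has dimension at most 10, whereas the category has 22 parameters of deformations over $W$, and its general deformation does not come from a twisted surface. In this paper we prove a global Torelli theorem which includes all of these deformations.

To state it, let $R$ be a $W$-algebra of finite type in which $p$ is nilpotent. A \emph{K3 category} over $R$ is a smooth proper $R$-linear category whose closed fibers are derived categories of twisted supersingular K3 surfaces. A \emph{marking} identifies the numerical Grothendieck groups of the fibers, after inverting $p$, with a fixed oriented $\Z[1/p]$-lattice $L$ of rank 24. Let $\fM$ be the \'etale sheaf of equivalence classes of marked K3 categories. Let $\fD(R)$ be the set of orthogonal $F$-gauges over $R$ with Hodge numbers $(1,22,1)$, equipped with an isometric map from $L$ to their rational Tate classes. This is a moduli problem of Rapoport--Zink type for an orthogonal group in 24 variables (compare \cite{HP}). Our main result, Theorem \ref{thm:main}, is that topological Hochschild homology defines a period morphism
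\[
  \rho\colon\fM\longrightarrow\fD,
\]
and that \emph{$\rho$ is an isomorphism for every odd $p$}. No polarization or ample cone is needed, the base need not be reduced or of characteristic $p$, and no part of the period domain is omitted.

Each $M_N$ is a closed subfunctor of $\fD$. Twisted surfaces occupy the divisors $\fD^{\langle e\rangle}$ along which an isotropic vector $e\in L$ is a primitive integral Tate class. Theorem \ref{thm:twisted} says that their moduli sheaf is the space of ample cones over $\fD^{\langle e\rangle}$. Restricted to $M_N$, this is the theorem of \cite{BL}. The three statements compare as follows.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|c|c|c}
 & \textbf{Objects} & \textbf{Periods} & \textbf{Dimension}\\ \hline
\cite{BL} & twisted surfaces & $M_N\cap\fD^{\langle e\rangle}$, ample cones & $\le10$ over $k$\\
Theorem \ref{thm:twisted} & twisted surfaces & $\fD^{\langle e\rangle}$, ample cones & $21$ over $W$\\
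Theorem \ref{thm:main} & categories & $\fD$ & $22$ over $W$
\end{tabular}
\end{center}

\noindent
We also address a question from the introduction of \cite{BL}, which asks for an interpretation of the missing fiber of a twistor family over $\mathbf A^1$. We show that as $\alpha$ tends to infinity in the universal twistor family of $X$, the category $D(X,\alpha)$ has a smooth proper limit. This limit is $D(Y)$, where $Y$ is the K3 surface whose Frobenius twist is $X$.

The theorems of \cite{BL} and \cite{Bragg1} are inputs to our proof, and we do not reprove them. Our other main input is the work of Gardner and Madapusi \cite{GM} on moduli of $F$-gauges. For commutative K3 surfaces, deformations have been described by displays in \cite{LZ,Lau}, and Kreutz \cite{Kreutz} gave a Rapoport--Zink uniformization of the polarized moduli space. In characteristic zero, Iwanari \cite{Iwanari} proved an infinitesimal Torelli theorem for Calabi--Yau categories. Moore \cite{Moore} and Kurama \cite{Kurama} compare deformations of varieties and gerbes with deformations of their categories, and Antieau and Bragg \cite{AB} studied the topological periodic homology of a twisted K3 surface over $k$.

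Three things are left open. We do not treat $p=2$. We do not know whether the condition on closed fibers follows from purely homological conditions. Finally, $\fM$ is a sheaf of equivalence classes, and we do not determine the group of marked autoequivalences.

\subsection{A brief outline of this paper}
Section \ref{sec:categories} contains the deformation theory of K3 categories, where the difficulty is to find generators which deform. In Section \ref{sec:periods} we define the period domain and the period morphism. In Section \ref{sec:morphism} we compare $\rho$ with the crystalline period and prove that it is formally \'etale. The differential is shown to be bijective at points of Artin invariant 1, and its determinant is then controlled on the projective varieties $M_N$. Section \ref{sec:applications} contains the Torelli theorems and the application to twistor families.

\begin{Remark}
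From now on $p$ is odd. We write $\Nilp$ for the category of $W$-algebras of finite type in which $p$ is nilpotent. Our moduli functors are defined on $\Nilp$, and $s$ usually denotes a closed point of the base.
\end{Remark}

\section{Categories}\label{sec:categories}

\subsection{K3 categories and markings}
By a category over $R$ we mean a small idempotent complete stable $R$-linear $\infty$-category. Base changes are derived, and a \emph{generator} is an object which generates as a thick subcategory. We use the following facts about smooth proper categories.
\begin{enumerate}
\item[(C1)] If $\cC,\cC'$ are smooth and proper, then so is $\Fun_R(\cC,\cC')=\cC^{\op}\otimes_R\cC'$, and $\cC_B=\Fun_R(\cC^{\op},\Perf B)$ for every $R$-algebra $B$ \cite[Chapter 11]{SAG}. Hence objects, functors and equivalences inherit two properties of perfect complexes. They glue along fiber products of surjections of connective rings \cite[\S16.2]{SAG}, and formal ones over a complete noetherian ring are algebraizable.
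\item[(C2)] Smooth proper categories satisfy \'etale descent and commute with filtered colimits of rings \cite{Toen08,Toen12}. In particular, Artin approximation applies to them and to equivalences between them.
\item[(C3)] Let $R$ be noetherian and $\mathcal A$ a dg algebra which is perfect over $R$. If $\mathcal A$ becomes smooth over $R/\mathfrak p$ for every minimal prime $\mathfrak p$, then it is smooth. Indeed, $R$ has a finite filtration whose quotients are modules over the rings $R/\mathfrak p$. This filters the functor $\Hom(\mathcal A,-)$ on bimodules by functors which commute with direct sums. The same filtration shows that an object which generates over each $R/\mathfrak p$ is a generator.
\end{enumerate}

\begin{Definition}
A \emph{K3 category} over $R\in\Nilp$ is a smooth proper category $\cC$ such that each closed fiber $\cC_s$ is equivalent to $D(X,\alpha)$, for some supersingular K3 surface $X$ over $k$ and some $\alpha\in\operatorname{Br}(X)$.
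\end{Definition}

The Hochschild homology sheaves of $(X,\alpha)$ on $X_{\text{\'et}}$ are the $\Omega^i_X$, because locally trivial autoequivalences act trivially on them. The descent spectral sequence degenerates for parity reasons, and the Serre functor is $[2]$. By base change, the Hochschild homology and cohomology of a K3 category are therefore projective modules. Their ranks are $1,22,1$, in degrees $-2,0,2$ and $0,2,4$ respectively, and they vanish in other degrees.

Over $k$, let $N(\cC)$ be the numerical Grothendieck group with the form $-\chi$. It is an \emph{extended supersingular K3 lattice} \cite[\S\S3.5, 4.1]{BL}. This means an even lattice $N$ of signature $(2,22)$ with $N^*/N\cong(\Z/p)^{2\sigma_0}$, and then $1\le\sigma_0\le11$. The Artin invariant $\sigma_0$ determines $N$. If $\sigma_0\leq 10$, then $N\cong\Lambda\oplus U_2$, where $\Lambda$ is a supersingular K3 lattice and $U_2$ is the hyperbolic plane. In this case $N$ contains $\Lambda\oplus U_2(p)$, of Artin invariant $\sigma_0+1$, with index $p$. So $L=N[1/p]$ is independent of $N$ up to isometry.

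We fix $L$ and an orientation of the positive planes in $L\otimes\mathbf R$. A \emph{vertex lattice} is an extended supersingular K3 lattice $N\subset L$ with $N[1/p]=L$. An ample class on $X$ orients the positive planes of $N(\cC)\otimes\mathbf R$. This orientation depends only on $\cC$, since derived equivalences of twisted K3 surfaces preserve orientations \cite{Bragg2}.

\begin{Definition}
A \emph{marking} of a K3 category $\cC$ over $R$ is a collection of orientation preserving isometries $m_s\colon L\to N(\cC_s)[1/p]$, indexed by the closed points, with the following property. For every $x\in L$ and every smooth $k$-scheme $Z$ over $\Spec R$, \'etale locally on $Z$ there are an object $E\in\cC_Z$ and an integer $n\neq0$ with $[E_z]=n\,m_z(x)$ at all closed points $z$. We let $\fM$ be the \'etale sheafification of the functor of equivalence classes of marked K3 categories.
\end{Definition}

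Two markings which agree at one point agree on its connected component. Indeed, Euler characteristics are constant along connected smooth curves, so the numbers $m_s(x)\cdot m'_s(y)$ are locally constant.

\subsection{Generators}
A generator need not deform along with its category. In this section we give two ways around this. They develop ideas used over $k[[t]]$ by Lowen and Van den Bergh \cite{LVdB} and by Blanc, Katzarkov and Pandit \cite{BKP}.

\begin{Lemma}\label{lem:cone}
Let $\cC$ be a category over a ring $A$, with a generator $G$ such that $\operatorname{Ext}^*(G,G)$ is bounded. Suppose that $\HH^3(\cC/A)=0$. Given $\theta_1,\dots,\theta_r\in\HH^2(\cC/A)$, there is a generator on which all $\theta_j$ vanish.
\end{Lemma}
\begin{proof}
Let $\Phi_j$ be the cone of $\theta_j\colon\id\to\id[2]$, and let $\theta\in\HH^2$. Consider morphisms from the arrow $\theta_j$ to the arrow $\theta_j[2]$ whose two components are $\theta$ and $\theta[2]$. Any two are homotopic, because the homotopies filling the square form a torsor under $\HH^3=0$. The transformations $\theta\Phi_j$ and $\Phi_j\theta$ from $\Phi_j$ to $\Phi_j[2]$ are both induced by such morphisms, so they agree. For $\theta=\theta_j$, one such morphism factors through the identity arrow of $\id[2]$, whose cone is zero. Thus $\theta_j\Phi_j=0$, and every $\theta_j$ vanishes on $\Phi_1\cdots\Phi_r(G)$.

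This object is a generator. For any $E$, the map $\theta_j^n\colon E\to E[2n]$ vanishes for large $n$. So $E[1]$ is a summand of its cone, which is an iterated extension of shifts of $\Phi_j(E)$.
\end{proof}

\begin{Lemma}\label{lem:algebraize}
Let $(A,\fm)$ be a power series ring over $W$, and let $(\cC_n)$ be a compatible system of smooth proper categories over the rings $A/\fm^n$. Suppose that its restriction to each of $A/I_1,\dots,A/I_r$ comes from a smooth proper category over that ring. Then the same holds for $A/I$ whenever $V(I)\subset\bigcup V(I_i)$.
\end{Lemma}
\begin{proof}
For a quotient $B$ of $A$, put $\widehat\cC(B)=\lim_n\cC_n\otimes_AB$. Mapping complexes in this category are perfect over $B$ and commute with base change. By the Artin--Rees lemma, the towers $(A/\fm^n\otimes^{\mathbf L}_AB)$ and $(B/\fm^nB)$ are pro-equivalent. So for $B=A/I_i$, (C1) identifies $\widehat\cC(B)$ with the given smooth proper category. Let $G$ be a generator of it.

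As $A$ is regular, $B$ is a perfect $A$-module, and restriction of scalars gives a right adjoint $i_*$ to $i^*\colon\widehat\cC(A)\to\widehat\cC(B)$. Let $Q(E)$ be the cone of $i^*i_*E\to E$. The Postnikov tower of $k\otimes^{\mathbf L}_AB$ gives the closed fiber of $i^*i_*E$ a finite filtration with quotients $E_k\otimes\operatorname{Tor}_j^A(k,B)[j]$, and the counit is the projection to the piece $j=0$. Hence $Q^n(G)_k$ is an iterated extension of objects $G_k[j]$ with $j\ge2n$. By properness and Nakayama's lemma, the map $G\to Q^n(G)$ vanishes for large $n$. Its fiber is an iterated extension of the $i^*i_*Q^j(G)$ with $j<n$. Thus $F_i=\bigoplus_{j<n}i_*Q^j(G)$ restricts to a generator of $\widehat\cC(A/I_i)$.

Let $\mathcal A$ be the derived endomorphism algebra of $\bigoplus F_i$. It is perfect over $A$ and smooth over each $A/I_i$. By (C3) it is smooth over $A/I$, and $\Perf(\mathcal A\otimes A/\fm^n)\simeq\cC_n$ for all $n$.
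\end{proof}

\subsection{Deformations}

\begin{Proposition}\label{prop:def}
Let $\cC$ be a K3 category over $R\in\Nilp$.
\begin{enumerate}
\item If $R'\to R$ is a surjection in $\Nilp$ with square-zero kernel $J$, then $\cC$ lifts to $R'$. The classes of lifts form a torsor under $\HH^2(\cC)\otimes J$, functorially in the extension.
\item If $R=k$, the deformation functor of $\cC$ is pro-represented by $W[[t_1,\dots,t_{22}]]$, and an equivalence between two deformations is unique up to isomorphism.
\end{enumerate}
\end{Proposition}
\begin{proof}
Write $R'=R\times_{R\oplus J[1]}R$, with structure maps $d_0$ and $d_1$. A \emph{gluing datum} is an equivalence $\gamma\colon d_0^*\cC\simeq d_1^*\cC$ lifting the identity of $\cC$. By (C1), the groupoid of lifts embeds fully faithfully in that of gluing data. We call the data in its image \emph{effective}.

The lifts of the identity functor to $R\oplus J[i]$ form the space $\operatorname{Map}(\id,\id\otimes J[i+1])$. Applying this with $i=2$ to the extension $R\oplus J[1]\to R$, we see that the classes of lifts of $\cC$ to $R\oplus J[1]$ inject into $\HH^3\otimes J=0$. So gluing data exist. Taking $i=1$, we see that their classes form a torsor under $\HH^2\otimes J$, and that their fundamental groups $\HH^1\otimes J$ vanish. The last fact gives the uniqueness in (2). For (1), we must show that every datum is effective.

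For $E\in\cC$, the ind-object $d_{1*}\gamma d_0^*E$ is an extension of $E$ by $E\otimes J[1]$. Its class defines an $R'$-linear natural transformation
\[
  o_\gamma\colon\id\to\id\otimes J[2].
\]
If $o_\gamma(E)=0$, then $\gamma d_0^*E\simeq d_1^*E$, so $E$ lifts to the fiber product of categories defined by $\gamma$. The endomorphism algebra of the lift is perfect over $R'$ and lifts that of $E$. If $E$ is a generator, this algebra is smooth by (C3), and so $\gamma$ is effective.

It follows that \emph{if one datum $\gamma$ is effective, then all are}. Indeed, by Lemma \ref{lem:cone} the corresponding lift has a generator killed by its $\HH^2$. Translating $\gamma$ by $\xi\in\HH^2\otimes J$ changes $o_\gamma$ by $\xi$, so all the obstructions vanish on the reduction of this generator.

Now let $A_0=W[[t_1,\dots,t_{22}]]$ and $t_0=p$. Suppose that $R=A_0/(t_0^{a_0},\dots,t_{22}^{a_{22}})$ and that $R'$ is obtained by doubling one exponent. Then $J\cong R$ and $o_\gamma\in\HH^2(\cC/A_0)$. By adjunction, $\HH^*(\cC/A_0)$ is computed by $R$-linear transformations from $\id\otimes_R\HH_*(R/A_0)$ to $\id$. Since $R$ is cut out by a regular sequence, $\HH_*(R/A_0)$ is free over $R$ and concentrated in even degrees. Thus $\HH^3(\cC/A_0)=0$, and $\gamma$ is effective by Lemma \ref{lem:cone}.

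Starting from a K3 category over $k$ and doubling the exponents in turn, we obtain a formal family over $A_0$. We make the first choices so that its restrictions to the rings $k[t_i]/(t_i^2)$, for $i\ge1$, give a basis of $\HH^2$. Along a small extension of Artinian rings, the lifts of a map from $A_0$ then correspond bijectively to the gluing data. Induction on the length proves (2).

Finally, consider any $R'\to R$ and any closed point $s$. Choose a power series ring $A$ surjecting onto $\widehat{R'_s}$. By (2), the formal completion of $\cC$ at $s$ extends to a formal family over $A$. It is algebraizable over $\widehat R_s$, and hence over $\widehat{R'_s}$ by Lemma \ref{lem:algebraize}. By Artin approximation, $\cC$ lifts on an \'etale neighborhood of $s$. So every gluing datum is effective \'etale locally, and therefore effective by (C2).
\end{proof}

\section{Periods}\label{sec:periods}

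\subsection{K3 gauges}
By an \emph{$F$-gauge} over a $p$-complete ring $R$ we mean a vector bundle $\cH$ on the syntomification $R^{\mathrm{syn}}$ \cite{Bhatt}. It has a de Rham realization $\cH_{\dR}$, which is a projective $R$-module with a Hodge filtration $\Fil^\bullet$ and graded pieces $\gr^i$. Its group of \emph{Tate classes} $\Gamma(R,\cH)=H^0(R^{\mathrm{syn}},\cH)$ maps to $\Fil^0$. The ring $\Gamma(R,\cO)$ consists of the continuous $\Z_p$-valued functions on $\Spec R/p$ \cite[\S8]{BhL}. Over a perfect field, an $F$-gauge is a lattice $H$ in an $F$-isocrystal, and $\cH_{\dR}=H/pH$ is filtered by the images of $H\cap p^i\varphi^{-1}H$.

\begin{Definition}
A \emph{K3 gauge} is an $F$-gauge of rank 24 with a perfect symmetric bilinear form, such that $\gr^1,\gr^0,\gr^{-1}$ have ranks $1,22,1$.
\end{Definition}

Let $G$ be a smooth affine group over $\Z_p$ and $\mu$ a cocharacter whose weights on $\operatorname{Lie}G$ are at most 1. By \cite[Theorems D and G]{GM}, the $G$-torsors of type $\mu$ on $R^{\mathrm{syn}}\otimes\Z/p^n$ form a smooth formal Artin stack with affine diagonal. Moreover, lifts of such a torsor along a nilpotent divided power thickening are equivalent to lifts of its Hodge filtration. We apply this to $G=\mathrm O_{24}$, and to its semidirect products with the standard representation and with the exterior square of that representation. For a semidirect product, the automorphisms of a torsor which are trivial on the associated $\mathrm O_{24}$-torsor are the sections of the associated bundle. Passing to the limit over $n$ gives the following for a K3 gauge $\cH$ over $R\in\Nilp$.
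\begin{enumerate}
\item[(G1)] On the category of all $R$-algebras, the isometries between two K3 gauges are represented by an affine scheme. So are the Tate classes of $\cH$, of $\wedge^2\cH$, and of their reductions modulo $p^n$, and these reductions have no negative cohomology. Hence the Tate classes of $\cH$ and $\wedge^2\cH$ are torsion free, and divisibility by $p^n$ is a closed condition.
\item[(G2)] Let $R'\to R$ have square-zero kernel $J$. The quadratic module $\cH_{\dR}$ lifts canonically to $R'$, as do the images of Tate classes. Lifts of $\cH$ correspond to isotropic lifts of the line $\Fil^1$, so they exist and form a torsor under $\Hom(\gr^1,\gr^0)\otimes J$. A Tate class extends if and only if its canonical lift is orthogonal to this line, and the extension is then unique.
\end{enumerate}

\begin{Lemma}\label{lem:tate}
Let $\cH$ be a K3 gauge over $R\in\Nilp$.
\begin{enumerate}
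\item We have $\Gamma(R,\cH)[1/p]=\Gamma(R_{\mathrm{red}},\cH)[1/p]$, and an element of this group is determined by its values at closed points.
\item Let $x_s\in\Gamma(k,\cH_s)[1/p]$ be given for all closed points. Suppose that on every smooth affine $k$-scheme over $\Spec R$ these are the values of a rational Tate class. Then the same is true on $\Spec R$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The obstruction in (G2) is additive and is killed by a power of $p$. This gives the first assertion of (1), and the second follows from (G1).

For (2) we induct on the dimension, and we may assume that $R$ is reduced. Suppose that $R$ is normal. After multiplying by a power of $p$, we have a Tate class on the smooth locus. It extends to $\Spec R$, being a section of an affine scheme defined outside codimension 2. To see that it has the correct value at a singular point, restrict to a connected smooth curve whose image contains that point and meets the smooth locus.

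In general, let $R^\nu$ be the normalization and $\mathfrak c$ the conductor. We have classes over $R^\nu$ and, by induction, over $R/\mathfrak c$. They agree over $R^\nu/\mathfrak c$ by (1). Since $R=R^\nu\times_{R^\nu/\mathfrak c}R/\mathfrak c$, they glue by (G1).
\end{proof}

\subsection{The period domain}

\begin{Definition}
A \emph{framing} of a K3 gauge $\cH$ over $R\in\Nilp$ is a homomorphism $L\to\Gamma(R,\cH)[1/p]$ compatible with the bilinear forms. We let $\fD(R)$ be the set of isomorphism classes of framed K3 gauges.
\end{Definition}

Framings lift uniquely along nilpotent thickenings by Lemma \ref{lem:tate}. So (G2) describes the lifts of a point of $\fD$, and the completion of $\fD$ at a $k$-point is the formal spectrum of a power series ring in 22 variables over $W$.

\begin{Lemma}\label{lem:equal}
Framed K3 gauges have no nontrivial automorphisms, so $\fD$ is an \'etale sheaf. Two elements of $\fD(R)$ are equal if they agree on all Artinian quotients of $R$. If $R$ is reduced, they are equal if they agree on each irreducible component.
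\end{Lemma}
\begin{proof}
Given two framed gauges, choose a lattice $\Sigma\subset L$ of rank 24 which maps to integral Tate classes of both. By (G1), the isometries which respect these classes form an affine $R$-scheme $I$. We claim that $I(B)$ has at most one element, for every $R$-algebra $B$.

Let $h$ be an isometry of $\cH_B$ with $ha=a$, where $a\colon\Sigma\otimes\cO\to\cH_B$ is the given map. Let $a^*$ be its adjoint. Then $\det(a^*)\det(a)$ is the discriminant of $\Sigma$, so the adjugate of $a$ provides a map $b$ with $ab=p^m$ for some $m$. Thus $p^m(1-h)=0$. In particular $h=1$ at geometric points, so $\det(1+h)\in\Gamma(B,\cO)$ is a unit. The Cayley transform $(1-h)(1+h)^{-1}$ is then a Tate class of $\wedge^2\cH_B$ killed by $p^m$. It vanishes by (G1), and so $h=1$.

Suppose that the two gauges agree on Artinian quotients. As $I$ is affine, it has a point over the faithfully flat $R$-algebra $\prod_s\widehat R_s$. By the claim, this point descends to $R$. For the last statement, $\widehat R_s$ injects into the product of the completed local rings of the components. Since the completions of $\fD$ are pro-representable, the two elements agree on Artinian quotients.
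\end{proof}

We next recall Ogus's description of the $k$-points \cite[\S\S3--4]{Ogus79}. A point of $\fD(k)$ is a self-dual $W$-lattice $H\subset L\otimes W$ such that $(H+\varphi H)/H$ has length one, where $\varphi$ acts through $W$. So $(H,p\varphi)$ is a supersingular K3 crystal, and $N_H=H\cap L$ is a vertex lattice.

For a vertex lattice $N$, the space $V_N=pN^*/pN$ has dimension $2\sigma_0$ over $\mathbf F_p$ and carries a non-split nondegenerate form, induced by $p^{-1}$ times that of $N$. A Lagrangian $K\subset V_N\otimes k$ is \emph{characteristic} if $K^+=K+\varphi K$ has dimension $\sigma_0+1$. In that case $K$ and $\varphi K$ are the only Lagrangians in $K^+$. Characteristic subspaces are parametrized by a smooth projective $k$-scheme $M_N$ of dimension $\sigma_0-1$. The rule $\varphi K=pH/(pN\otimes W)$ is a bijection between $M_N(k)$ and the set of $H\in\fD(k)$ containing $N$. From the description of the Hodge filtration, we get
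\begin{equation}\label{eq:kernels}
  \ker(N\otimes k\to\cH_{\dR})=\varphi K,\qquad \ker(N\otimes k\to\gr^0)=K^+.
\end{equation}
We have $N_H=N$ exactly when $K\cap V_N=0$. This holds on a dense open subset of $M_N$, which we call the \emph{open stratum}. Each connected component of $M_N$ also contains a point with $\sigma_0(N_H)=1$.

Let $\fD_N\subset\fD$ be the subfunctor on which $N$ maps to integral Tate classes. It is closed by (G1).

\begin{Lemma}\label{lem:domain}
If $R$ is a domain, every element of $\fD(R)$ lies in some $\fD_N(R)$.
\end{Lemma}
\begin{proof}
With $\Sigma$ as above, $\Sigma\subset N_H\subset\Sigma^*$ at every closed point. So finitely many of the closed subfunctors $\fD_N$ cover $\Spec R$, and one of them contains it.
\end{proof}

\subsection{The gauge of a K3 category}
In this section we construct the period morphism. A \emph{regular base} $(A,I)$ is either the completion of a polynomial ring over $W$ along an ideal $I$ containing $p$, or a smooth $k$-algebra with $I=0$. A \emph{formal K3 category} $\cC$ over $A$ is a compatible system of K3 categories $\cC_n$ over $A/I^n$. Its objects are compatible systems of objects, and we put $\HH_i(\cC)=\lim\HH_i(\cC_n)$.

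\begin{Proposition}\label{prop:gauge}
A formal K3 category $\cC$ over a regular base $A$ determines a K3 gauge $\cH(\cC)$ over $A$, compatibly with equivalences and with continuous maps of regular bases, such that $\gr^i=\HH_{2i}(\cC)$. Each object $E$ has a class $\ch(E)\in\Gamma(A,\cH(\cC))$, which is additive in $E$ and lifts the Hochschild Chern character in $\gr^0$. We have $\ch(E)\cdot\ch(F)=-\chi(E,F)$.
\end{Proposition}
\begin{proof}
We write $\THH$ for $p$-completed topological Hochschild homology, regarded as a cyclotomic spectrum \cite{NS}, and $\mathbf T$ for the circle.

\emph{Step 1: a cyclotomic module.} Since $\THH$ is symmetric monoidal and $\cC_n$ is dualizable, $\THH(\cC_n)$ is a perfect module over $\THH(A/I^n)$, compatibly with base change. By \cite{DM}, $\THH(A)=\lim\THH(A/I^n)$. It follows that $T=\lim\THH(\cC_n)$ is a perfect $\THH(A)$-module which induces the given ones. Indeed, generators of the lowest homotopy group lift compatibly up the tower, so induction on the Tor amplitude reduces this to projective modules, where idempotents lift. The terms are uniformly bounded below, so $T$ is a cyclotomic module.

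\emph{Step 2: a filtered module.} Let $S$ be a quasiregular semiperfectoid $A$-algebra, with prismatic cohomology $\Delta_S$ and Nygaard filtration $\cN^\bullet$. By \cite[\S7]{BMS} and \cite[\S13]{BS}, the spectrum $\THH(S)$ is even, and
\[
  \pi_{2i}\TC^-(S)=\cN^i\widehat\Delta_S\{i\},\qquad\pi_{2i}\TP(S)=\widehat\Delta_S\{i\}.
\]
Put $T_S=T\otimes_{\THH(A)}\THH(S)$. Its base change to $S$ has homotopy groups $\HH_*(\cC)\otimes S$. So $T_S$ is built from even shifts of projective modules, and the attaching maps vanish by evenness. The homotopy fixed point and Tate spectral sequences therefore degenerate. Hence $P=\pi_*T_S^{h\mathbf T}$ is a finite projective graded module over $\pi_*\TC^-(S)$, with
\[
  P\otimes_{\pi_*\TC^-(S)}S=\HH_*(\cC)\otimes S,\qquad P\otimes_{\mathrm{can}}\pi_*\TP(S)=\pi_*T_S^{t\mathbf T}.
\]

\emph{Step 3: the pairing.} Reversing the cyclic order identifies $\THH(\cC_n^{\op})$ with $\THH(\cC_n)$. This respects products and the Frobenius, and inverts the circle action. On $\pi_{2i}\TC^-(S)$ the corresponding involution is the Adams operation for $-1$, which acts by $(-1)^i$ \cite[\S9.4]{BMS}. After multiplying by $(-1)^i$ in degree $2i$, we get a linear identification of the modules $P$ for $\cC^{\op}$ and $\cC$. The functors $\Hom\colon\cC_n^{\op}\otimes\cC_n\to\Perf(A/I^n)$ then give a bilinear form $b$ on $P$. It is perfect, because it reduces to the duality pairing on Hochschild homology. The cyclotomic Frobenius gives a map
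\[
  P\otimes_\varphi\pi_*\TP(S)\to P\otimes_{\mathrm{can}}\pi_*\TP(S).
\]
This map respects perfect forms on modules of the same rank, so it is an isomorphism.

\emph{Step 4: descent.} These data are those of a vector bundle on $S^{\mathrm{syn}}$ \cite[Example 6.1.7]{Bhatt}, except that $\Delta_S$ has been Nygaard completed. We remove the completion in the usual way (compare \cite[\S2]{Manam}). The Frobenius sends $\cN^i$ into the $i$th power of the prismatic ideal, so the map $\varphi\colon\pi_*\TC^-(S)\to\pi_*\TP(S)$ factors canonically through $\bigoplus_i\Delta_S\{i\}$. Base change of $P$ to this ring gives, in degree 0, a projective $\Delta_S$-module $M$ with $M\otimes\widehat\Delta_S=\pi_0T_S^{t\mathbf T}$. Give $M$ the preimage of the filtration defined by $P$. Locally, an adapted basis of $\pi_0T_S^{t\mathbf T}$ can be approximated modulo $\cN^3$ by a basis of $M$, which is again adapted. So $M$ is a finite projective filtered module, and by construction it is an $F$-gauge. Quasisyntomic descent gives $\cH(\cC)$, with a perfect form $b$.

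An object $E$ gives a cyclotomic map $\THH(A)\to T$, and hence a Tate class $\ch(E)$. It is additive, lifts the Hochschild Chern character, and satisfies $b(\ch E,\ch F)=\chi(E,F)$.

\emph{Step 5: symmetry.} At a closed point $\chi$ is symmetric of rank 24. So the Chern characters span the isocrystal there, and $b$ is symmetric there. We equip $\cH(\cC)$ with the form $-(b+b^{\mathrm t})/2$. Its determinant relative to $-b$ lies in $\Gamma(A,\cO)$ and equals 1 at closed points, so it is perfect.
\end{proof}

Over $k$, the map $\ch$ factors through $N(\cC)$, because its image spans. Now let $\cC$ be a marked K3 category over $R\in\Nilp$. Write $R=A/I$ for a regular base, and lift $\cC$ to a formal K3 category over $A$ by Proposition \ref{prop:def}. Restrict its gauge to $R$. By the definition of a marking and Lemma \ref{lem:tate}, the maps $\ch\circ\, m_s$ come from a unique framing.

On an Artinian local quotient of $R$, the resulting framed gauge is pulled back from the universal deformation of the closed fiber. By Lemma \ref{lem:equal}, it is therefore independent of our choices and compatible with base change.

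\begin{Definition}
The morphism $\rho\colon\fM\to\fD$ so obtained is the \emph{period morphism}.
\end{Definition}

\section{The Period Morphism}\label{sec:morphism}

\subsection{Comparison with crystalline periods}
We begin by stating the results of \cite{BL} and \cite{Bragg1} in our notation. Let $e\in L$ be primitive and isotropic. Let $\fD^{\langle e\rangle}\subset\fD$ be the locally closed subfunctor on which $e$ is an integral Tate class that is not divisible by $p$ at any point. For $H\in\fD^{\langle e\rangle}(k)$, put $\Lambda_H=(N_H\cap e^\perp)/\Z e$.

The orientation selects one half of the positive cone in $(e^\perp/e)\otimes\mathbf R$, namely the half which contains the ample classes when $e$ is the class of a point. An \emph{ample cone} for $H$ is a chamber cut out in this half by the $(-2)$-vectors of $\Lambda_H$. An ample cone for a family is a choice of chambers at its closed points which, Zariski locally, have a vector in common. This is Ogus's notion, restricted to one half of the positive cone.

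\begin{Theorem}[Ogus, Bragg--Lieblich, Bragg]\label{thm:known}\leavevmode
\begin{enumerate}
\item Let $\cC\simeq D(X,\alpha)$ be a marked K3 category over $k$. The twisted Mukai crystal defines a point $H=H^{\mathrm{cr}}(\cC)$ of $\fD(k)$ with $N_H=N(\cC)$. Two marked K3 categories over $k$ are equivalent if and only if these points coincide.
\item Let $e$ be a primitive isotropic vector of a vertex lattice $N$. Ample cones are parametrized by a scheme $P_{N,e}$, which is \'etale and surjective over the open subset of $M_N$ where $e/p\notin H$. \'Etale locally on $P_{N,e}$ there is a marked family of twisted K3 surfaces, with point class $e$, whose crystals and ample cones are the tautological ones. If $e\cdot N=\Z$, this family is untwisted and exists globally.
\item Two marked twisted K3 surfaces over $k$ with point class $e$, with the same crystal and the same ample cone, are isomorphic.
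\end{enumerate}
\end{Theorem}

Part (1) is the refined derived Torelli theorem of \cite[\S3]{Bragg1}, together with the preservation of orientations \cite{Bragg2}. Parts (2) and (3) are the Torelli theorems of \cite[\S5.1]{BL}. To translate them, note that $e\cdot N$ is $\Z$ or $p\Z$. Accordingly $N=\Lambda\oplus U_2$ or $N=\Lambda\oplus U_2(p)$, with $e$ a standard basis vector of the second summand. These are the untwisted and the twisted cases of loc.\ cit. The families are marked in our sense: locally they carry a twisted vector bundle, whose products with line bundles from $\Lambda$ have constant Mukai vectors spanning $N\otimes\mathbf Q$.

We call the bases of the families in (2) \emph{charts}. As $e$ varies they cover $M_N$. For $\sigma_0\le10$ one takes $e\cdot N=\Z$. For $\sigma_0=11$ one uses that every nonzero isotropic vector of $V_N$ lifts to a primitive isotropic $e\in pN^*$ \cite[\S4.2]{BL}.

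\begin{Proposition}\label{prop:compare}
For a marked K3 category $\cC$ over $k$ we have $\rho(\cC)=H^{\mathrm{cr}}(\cC)$. In particular, $\rho$ is bijective on $k$-points.
\end{Proposition}
\begin{proof}
Both lattices contain $N=N(\cC)$. Let $K\in M_N(k)$ correspond to $H^{\mathrm{cr}}(\cC)$, and $K_1$ to $\rho(\cC)$. Suppose first that $\sigma_0(N)=11$.

Let $v\in V_N$ be nonzero and isotropic, and lift it to $e$ as above. By Theorem \ref{thm:known} we may write $\cC=D(X,\alpha)$ with point class $e$. Then $N\cap e^\perp$ consists of the classes of rank zero, and its quotient by $e$ is $\Pic X$. The characteristic subspace $K_X$ of $X$ is the image of $K\cap v^\perp$ in $(v^\perp/v)\otimes k$ \cite[\S3.5]{BL}. The kernel of $c_1\colon\Pic X\otimes k\to H^1(X,\Omega^1)$ is $K_X^+$ \cite[\S3.3]{BL}.

The descent spectral sequence exhibits $H^1(X,\Omega^1)$ as a subquotient of $\HH_0(\cC)$. The Hochschild Chern character of a twisted sheaf supported on a curve $C$ maps, up to a universal sign, to the class of its support cycle. Indeed, both classes come from $H^1_C(X,\Omega^1)$. There they can be compared \'etale locally at the generic points of $C$, where $\alpha$ is trivial. By \eqref{eq:kernels}, $K_1^+$ is the kernel of the Hochschild Chern character on $N\otimes k$. We conclude that
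\begin{equation}\label{eq:inclusion}
  K_1^+\cap v^\perp\subset K^++kv\qquad\text{for every nonzero isotropic }v\in V_N.
\end{equation}

Suppose that the 12-dimensional spaces $K^+$ and $K_1^+$ differ. By \eqref{eq:inclusion} their sum has dimension at most 14. If $v$ is not in this sum, then \eqref{eq:inclusion} gives $K_1^+\cap v^\perp\subset K^+$. In that case $K_1^+\cap v^\perp=K_1^+\cap K^+$ has dimension 11, and $v$ is orthogonal to it. So all isotropic vectors of $V_N$ lie in two $\mathbf F_p$-subspaces of dimension at most 14. This is impossible, as there are $(p^{11}+1)(p^{10}-1)>2p^{14}$ nonzero ones.

Thus $K^+=K_1^+$, and $K_1$ is $K$ or $\varphi K$. In the second case $K^+$ would be stable under $\varphi$. Then so would its orthogonal complement $K\cap\varphi K$, which contradicts $K\cap V_N=0$. So $K_1=K$.

In general, choose a vertex lattice $N\subset N(\cC)$ of Artin invariant 11. By Theorem \ref{thm:known}, $\cC$ is a fiber of the family over a chart $Z\to M_N$. The period of this family lies in $\fD_N$, since $Z$ is reduced. By \eqref{eq:kernels}, the kernel of $N\otimes\cO_Z\to\cH_{\dR}$ is a subbundle with fibers $\varphi K_1$. It agrees with the Frobenius pullback of the tautological bundle over the open stratum, and hence everywhere.
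\end{proof}

\begin{Proposition}\label{prop:DN}
For every vertex lattice $N$ there is an isomorphism $\fD_N\cong M_N$, under which the period of the family over a chart is the given map $Z\to M_N$.
\end{Proposition}
\begin{proof}
By (G2), the tangent space of $\fD_N$ at $H$ is
\begin{equation}\label{eq:tangent}
  \{\xi\in\Hom(\gr^1,\gr^0)\mid\xi(\gr^1)\perp N\}.
\end{equation}
By \eqref{eq:kernels} it has dimension $22-(23-\sigma_0)=\sigma_0-1$. On a chart $Z$, the maps from $N\otimes\cO_Z$ to $\cH_{\dR}$ and to $\gr^0$ have constant rank. Their kernels are $F^*K$ and $K+F^*K$ by Proposition \ref{prop:compare}. The second kernel determines $K$ in any infinitesimal deformation. So $Z\to\fD_N$ is injective, and hence bijective, on tangent spaces.

The completed local ring of $\fD_N$ is therefore $W[[t_1,\dots,t_{\sigma_0-1}]]/I$ with $I\subset(p)$. If $p\notin I$, then $\fD_N$ has a point over $W/p^2$. The Gram matrix of $N$ modulo $p^2$ then factors through $\gr^0$, which has rank 22. But its image needs 24 generators, because $pN^*\subset N$. So $I=(p)$, and $Z\to\fD_N$ is an isomorphism on completions.

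Now take an element of $\fD_N(R)$. On Artinian local quotients of $R$ it comes from a chart. So $pR=0$, and the two kernels are subbundles of $V_N\otimes R$ whose formation commutes with base change. The first is a Lagrangian inside the second. The other Lagrangian inside the second is characteristic, as can again be checked on Artinian quotients. This defines a morphism $\fD_N\to M_N$ compatible with the charts. It is injective by Lemma \ref{lem:equal}, and it is surjective as a map of \'etale sheaves because the charts cover $M_N$.
\end{proof}

\subsection{The infinitesimal Torelli theorem}
Let $\cC$ be a marked K3 category over $R$. Applying $\rho$ to the trivial extensions $R\oplus J$ gives a linear map
\[
  d\rho\colon\HH^2(\cC)\to\Hom(\gr^1,\gr^0)=\Hom(\HH_2(\cC),\HH_0(\cC))
\]
of projective modules of rank 22, compatible with base change. For any square-zero extension $R'\to R$, the map from lifts of $\cC$ to lifts of $\rho(\cC)$ is equivariant for $d\rho\otimes J$. This is because both torsor structures are induced by the addition map $R'\times_R(R\oplus J)\to R'$.

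\begin{Theorem}\label{thm:local}
The map $d\rho$ is an isomorphism. Hence, along any nilpotent thickening in $\Nilp$, lifts of a marked K3 category correspond bijectively to lifts of its period.
\end{Theorem}
\begin{proof}
It suffices to treat $R=k$. By Proposition \ref{prop:compare}, the assertion then depends only on the period $H$.

\emph{Suppose that $\sigma_0(N_H)=1$.} Put $N=N_H$. By \eqref{eq:kernels}, $\gr^0=(N/pN^*)\otimes k$. Let $u\in N$ have nonzero isotropic image in $N/pN^*$, and put $N_u=\{y\in N\mid y\cdot u\in p\Z\}$. Its dual is $N^*+\Z u/p$, so it is a vertex lattice. Its image spans the hyperplane $u^\perp\subset\gr^0$, so by \eqref{eq:tangent} the tangent space of $\fD_{N_u}$ at $H$ is $\Hom(\gr^1,ku)$. By Proposition \ref{prop:DN}, the family over a chart of $M_{N_u}$ shows that this line lies in the image of $d\rho$. The isotropic vectors span $N/pN^*$, so $d\rho$ is surjective, and hence bijective.

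\emph{Suppose that $\sigma_0(N_H)\le10$.} Write $N=N_H=\Lambda\oplus U_2$. Choose a vector in the selected half of the positive cone of $\Lambda\otimes\mathbf R$ which is orthogonal to no $(-2)$-vector of $\Lambda^*$. The chambers containing it define a section of $P_{N,e}\to M_N$. We obtain a marked family of K3 surfaces over all of $M_N$. If $\lambda$ is its Hodge bundle, its relative Serre functor is $-\otimes\lambda[2]$. Therefore $\HH_2\cong\lambda$ and $\HH^2\cong\HH_0\otimes\lambda^{-1}$.

The source and target of $d\rho$ are thus isomorphic vector bundles on $M_N$, and $\det(d\rho)$ is a regular function on a smooth projective scheme. It is locally constant. Every connected component contains a point of Artin invariant 1, so it vanishes nowhere.

\emph{Suppose that $\sigma_0(N_H)=11$.} Put $N=N_H$. On each chart, the points where $d\rho$ is not bijective form the zero set of a section of a line bundle. They therefore form a closed subset of $M_N$ which is empty or of dimension at least 9. By the previous case it lies in the open stratum.

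But the open stratum contains no complete curve. Indeed, by \cite[\S3.1]{BL} it carries a line bundle $\mathcal L$ such that $\mathcal L\otimes F^{*\sigma_0}\mathcal L$ is trivial and $F^{*\sigma_0-1}K$ is a sum of Frobenius pullbacks of $\mathcal L$. So the ample bundle $\det K^\vee$ is torsion there. Our closed subset is therefore empty.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{A Torelli theorem for K3 categories}
We can now prove our main result.

\begin{Theorem}\label{thm:main}
If $p\geq3$, then the period morphism $\rho\colon\fM\to\fD$ is an isomorphism. That is, over any $R\in\Nilp$, every framed K3 gauge is \'etale locally the period of a marked K3 category, and two marked K3 categories with the same period are \'etale locally equivalent. Moreover, in the latter case any marked equivalence between their fibers at a closed point extends to an \'etale neighborhood of that point.
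\end{Theorem}
\begin{proof}
Let $\cC_1$ and $\cC_2$ have the same period, and let $s$ be a closed point. By Proposition \ref{prop:compare} there is a marked equivalence between the fibers at $s$. By Theorem \ref{thm:local} and Proposition \ref{prop:def}(2), any such equivalence extends to the formal completions. By (C1) it extends over $\widehat R_s$, and by Artin approximation over a connected \'etale neighborhood of $s$. It respects the markings at $s$, and hence everywhere. This proves injectivity and the last assertion.

For surjectivity, let $x\in\fD(R)$, and work \'etale locally near a closed point $s$. By Theorem \ref{thm:local} we may assume that $R$ is reduced. Let $R_1,\dots,R_r$ be the coordinate rings of the irreducible components through $s$. By Lemma \ref{lem:domain} and Proposition \ref{prop:DN}, each restriction $x|_{R_i}$ is a map to some $M_{N_i}$. After \'etale localization it lifts to a chart, and so it is the period of a marked K3 category $\cC_i$ over $R_i$.

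By Proposition \ref{prop:compare} and Theorem \ref{thm:local}, there is a formal family over $\widehat R_s$ with period $x$, and it restricts to the completion of each $\cC_i$. By Proposition \ref{prop:def}(2), it extends to a power series ring surjecting onto $\widehat R_s$. Lemma \ref{lem:algebraize} shows that it comes from a smooth proper category over $\widehat R_s$. By (C1), this category restricts to the base change of each $\cC_i$. We apply Artin approximation to the category together with these equivalences, keeping the data at $s$ fixed. We obtain, near $s$, a smooth proper category $\cC$ over $R$ with equivalences $\cC|_{R_i}\simeq\cC_i$.

In particular $\cC$ is a K3 category. The markings of the $\cC_i$ agree at $s$, so after shrinking they agree on all intersections. They define a marking of $\cC$, because a connected smooth scheme over $\Spec R$ maps into one component. Finally, $\rho(\cC)=x$ by Lemma \ref{lem:equal}.
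\end{proof}

\subsection{A Torelli theorem for twisted K3 surfaces}
Fix a primitive isotropic $e\in L$. A \emph{twisted K3 surface} over $R\in\Nilp$ is a $\mathbf G_m$-gerbe on a smooth proper algebraic space $X/R$ whose closed fibers are supersingular K3 surfaces. Its twisted perfect complexes form a K3 category. Let $\fS_e$ be the \'etale sheaf of isomorphism classes of twisted K3 surfaces with a marking which takes $e$ to the class of a point. Let $\fP_e$ be the sheaf of points of $\fD^{\langle e\rangle}$ equipped with an ample cone.

The period of such a surface lies in $\fD^{\langle e\rangle}$. Indeed, \'etale locally the gerbe has an $R$-point. We may lift the gerbe and the point to a regular base, and the Chern character of the point is then an integral Tate class. The ample cones of the fibers form an ample cone for the family. To see this, pull back to smooth alterations of the components of the base. There a multiple of any class in $e^\perp$ is locally the class of a complex of rank zero, and ampleness of its determinant is an open condition. We obtain a morphism $\rho^a\colon\fS_e\to\fP_e$.

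\begin{Theorem}\label{thm:twisted}
If $p\geq 3$, then $\rho^a\colon\fS_e\to\fP_e$ is an isomorphism of sheaves on $\Nilp$. Both are formally smooth of relative dimension 21 over $W$.
\end{Theorem}
\begin{proof}
We first observe that an equivalence between twisted K3 surfaces which is induced by an isomorphism at $s$ is induced by an isomorphism near $s$. Near $s$, its kernel is a flat twisted sheaf whose support is finite over the first factor, and it is locally free of rank one over that factor. So it is an invertible twisted sheaf on the graph of an isomorphism, which amounts to an isomorphism of gerbes. Injectivity of $\rho^a$ now follows from Theorem \ref{thm:known}(3) and the last assertion of Theorem \ref{thm:main}.

Next consider a square-zero extension with kernel $J$. The lifts of a twisted K3 surface are unobstructed. They form a torsor under $\Theta\otimes J$, where $\Theta$ is an extension of $H^1(X,T_X)$ by $H^2(X,\cO_X)$ and has rank 21.

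On the other side, $e$ is nonzero in $\gr^0$ at every $H\in\fD^{\langle e\rangle}(k)$. Otherwise, taking $N=N_H$ in \eqref{eq:kernels}, it would give a nonzero isotropic vector of $V_N\cap K^+$. Such a vector lies in $K$ or in $\varphi K$, which contradicts $K\cap V_N=0$. So by (G2), the lifts of a point of $\fP_e$ exist and form a torsor under $\Hom(\gr^1,e^\perp)\otimes J$, where $e^\perp\subset\gr^0$ has rank 21.

By our first observation, applied over $k[\varepsilon]$, the map $\Theta\to\HH^2$ is injective on closed fibers. By Theorem \ref{thm:local}, the map $\Theta\to\Hom(\gr^1,e^\perp)$ is then an isomorphism. So $\rho^a$ is bijective on lifts.

It remains to prove surjectivity, and we may now assume that $R$ is reduced. On each irreducible component the period lies in some $\fD_N$. By the proof of Lemma \ref{lem:domain} we may take $N=N_H$ for one of its points, so that $e$ is primitive in $N$. By Proposition \ref{prop:DN} and Theorem \ref{thm:known}(2), the required family exists \'etale locally on each component.

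We add the components one at a time. By injectivity, the new family and the one already constructed are \'etale locally isomorphic on the scheme-theoretic intersection of their bases. They glue along this closed subscheme by \cite{AHHLR}. The resulting family has the correct period by Lemma \ref{lem:equal}, and it has the correct ample cones.
\end{proof}

\subsection{Degenerations and the fiber at infinity}
We define K3 categories over a curve by gluing over affine open subsets.

\begin{Corollary}\label{cor:good}
Let $C$ be a smooth connected curve over $k$, and let $\cC$ be a marked K3 category over a dense open subset. After pullback along a finite separable cover $C'\to C$ by a smooth curve, $\cC$ extends to a marked K3 category over $C'$. The new fibers are unique up to marked equivalence.
\end{Corollary}
\begin{proof}
The period lies in some $\fD_N=M_N$, so it extends uniquely to $C$. This gives the uniqueness. By Theorem \ref{thm:main}, each missing point has an \'etale neighborhood carrying a marked category with this period, and that category is equivalent to $\cC$ over a finite separable extension of the function field. Let $C'$ be the normalization of $C$ in a Galois extension containing all these fields. Each missing point of $C'$ then has a Zariski neighborhood carrying a marked category which is equivalent to $\cC$ away from that point. We glue these to $\cC$.
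\end{proof}

Let $X$ be a supersingular K3 surface. Its \emph{universal twistor family} \cite[\S2.2]{BL} is the tautological family of $\mu_p$-gerbes on $X$ over the identity component $\mathbf A^1$ of the algebraic group $H^2(X,\mu_p)$.

\begin{Corollary}
The marked K3 category of the universal twistor family of $X$ extends over a finite cover of $\mathbf P^1$. Its fibers over $\infty$ are equivalent to $D(Y)$, where $Y$ is the K3 surface with $Y^{(p)}\cong X$.
\end{Corollary}
\begin{proof}
By Corollary \ref{cor:good} we need only compute the limit of the periods. Let $\Lambda=\Pic X$, let $\sigma=\sigma_0(X)$, and let $K$ be the characteristic subspace of $X$. The family is marked by $N=\Lambda\oplus U_2(p)$. Write $e,f$ for the standard basis of $U_2(p)$. By \cite[\S\S3.2, 3.5]{BL}, its periods are the subspaces
\[
  K(B)=\big\langle x+(x\cdot B)e\ \ (x\in K),\ \ f+B+\tfrac{B^2}{2}e\big\rangle,
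\]
where $B\in(p\Lambda^*/p\Lambda)\otimes k$ is taken modulo $K$ and satisfies $B-\varphi B\in K^+$.

Choose a basis of $K$ of the form $x_i=\varphi^i(x_0)$, for $0\le i<\sigma$. The condition on $B$ says that $x_i\cdot B=t^{p^i}$ for a parameter $t$. Let $t$ tend to infinity. The line spanned by $x_{\sigma-1}+t^{p^{\sigma-1}}e$ tends to $ke$. For $i<\sigma-1$, the vector $x_i-t^{p^i-p^{\sigma-1}}x_{\sigma-1}$ of $K(B)$ tends to $x_i$. So the limit contains $(K\cap\varphi^{-1}K)\oplus ke$, and it is either $K\oplus ke$ or $\varphi^{-1}K\oplus ke$.

The first of these meets $K(0)=K\oplus kf$ in codimension one, so it lies in the other family of Lagrangians. The limit is therefore $\varphi^{-1}K\oplus ke$. Since $Y$ has characteristic subspace $\varphi^{-1}K$, the corresponding lattice is $H^2(Y/W)\oplus We/p\oplus Wf$. This is the Mukai crystal of $Y$, and the result follows from Proposition \ref{prop:compare}.
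\end{proof}

\begin{Remark}
This resembles the quantizations of Bezrukavnikov and Kaledin \cite{BK}, which deform the structure sheaf of a symplectic variety $Y$ to an Azumaya algebra on $Y^{(p)}$.
\end{Remark}

\end{document}
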